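# Functoriality of Derived Hecke Correspondences

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a reductive group has no discrete series, a tempered Hecke eigensystem occupies several consecutive degrees of cohomology, and it cancels out of every Lefschetz number. Prasanna and Venkatesh conjectured that these degrees are linked by a rational exterior algebra, realized at infinity by Lie algebra cohomology and at the finite places by derived Hecke operators. We construct such an algebra for orthogonal, symplectic and unitary groups over an arbitrary number field, for sufficiently regular coefficients.

We also prove that it is functorial: the algebra, and the element of it by which a derived Hecke operator acts, are determined by the transfer of the eigensystem to $GL_N$. In particular, they do not depend on the inner form. No Galois representations are used. The proof takes place on a boundary stratum of a larger locally symmetric space.

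## 1. Introduction

### 1.1. Geometric overview

**1.1.1. What Lefschetz numbers miss.** The topological trace formula of Goresky and MacPherson [GM] computes the alternating sum of the traces of a Hecke correspondence on the weighted cohomology of a locally symmetric space $X$ for a group $G$. Put $\delta=\operatorname{rank}G_\infty-\operatorname{rank}K_\infty$. A tempered cuspidal eigenspace $H\subset H^*(X,\mathbf E)$ satisfies
$$\dim H^{b+p}=\binom{\delta}{p}\dim H^b,$$
where $b$ is its lowest degree. If $\delta>0$ it therefore contributes nothing to the alternating sum. One would like to know what structure on $H$ causes the cancellation.

**1.1.2. Two kinds of operators.** Prasanna and Venkatesh [PV] make $H\otimes\mathbb C$ a free module over the exterior algebra of a $\delta$-dimensional complex vector space $\mathfrak a^*$. Their construction is transcendental. Venkatesh [Ve] inserts a torsion class of degree one into a Hecke correspondence. The resulting *derived Hecke operator* raises degrees by one, but it exists only with finite coefficients.

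They conjecture that both kinds of operator come from a single rational vector space, dual to a motivic cohomology group of the adjoint motive. That motive depends only on the Langlands parameter. So the conjecture predicts that the operators have a common rational source, and that this source respects functoriality. We prove both predictions for the classical groups, for sufficiently regular $\mathbf E$.

**1.1.3. The method.** Let $\tau_i$ be a cuspidal constituent of the transfer of $H$, and let $H_i\subset H^*(X_i,\mathbf E_i)$ be its eigenspace on the locally symmetric space of a general linear group. There is no evident map between $X$ and $X_i$. However, $X_i\times X$ is, up to a finite covering, a boundary stratum of the space $\widetilde X$ of a larger classical group.

Because $\tau_i$ occurs in the transfer, an Eisenstein series on $\widetilde X$ has a pole. The boundary values of its residual classes form a subspace $\Delta_i\subset H_i\otimes H$, which resembles the graph of a comultiplication. This subspace has a topological definition. It is therefore rational, and the derived Hecke correspondences of $\widetilde X$ respect it. A computation at infinity shows that the only operators of degree one which respect all the $\Delta_i$ are those of $\mathfrak a^*$.

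### 1.2. The data

**1.2.1. Groups and coefficients.** Let $F$ be a number field with adeles $\mathbb A$. Let $W$ be a nondegenerate quadratic or symplectic space over $F'=F$, or a Hermitian space over a quadratic extension $F'$. Let $G$ be the identity component of its isometry group, assumed to be neither trivial nor the split $SO(2)$. Let $N$ be the dimension of the standard representation of the dual group.

Fix a finite set $S$ of finite places, containing those above 2 and those ramified in $F'$. Fix a neat level $K=K_SK^S$, where $K^S$ is the stabilizer of a lattice which is self-dual outside $S$. Put
$$X=G(F)\backslash G(\mathbb A)/K_\infty K,$$
with $K_\infty$ maximal compact. Let $k\subset\mathbb C$ be a number field which splits all the groups and contains all the Hecke eigenvalues considered below, and let $\mathfrak o$ be its ring of integers.

Let $E$ be an irreducible representation of $\operatorname{Res}_{F/\mathbb Q}G$ over $k$, with local system $\mathbf E$. At each complex embedding, the infinitesimal character of $E$ has $N$ eigenvalues in the standard representation, which we call *weights*. We say that $E$ is *well spaced* if, at each embedding, any two of the $N$ weights differ by at least 3.

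**1.2.2. Eigenspaces with a transfer.** Let $H\subset H^*(X,\mathbf E)$ be a nonzero generalized eigenspace of the Hecke operators outside $S$. We say that $H$ *has transfer* $\tau=\tau_1\boxplus\dots\boxplus\tau_r$ if the following hold.

- **(T1)** $H\otimes\mathbb C$ lies in the cuspidal cohomology.
- **(T2)** The $\tau_i$ are distinct, unitary, conjugate self-dual cuspidal representations of $GL_{N_i}(\mathbb A_{F'})$. For each cuspidal $\pi$ contributing to $H$, the representation $\tau$ is the standard transfer of $\pi$ at every place outside $S$, the archimedean places included.

For cuspidal eigensystems with well spaced $E$, this is what the endoscopic classification asserts ([Ar] and [Mok] in the quasi-split case). We take it as a definition, so nothing below depends on that classification.

Write $\nu=|\det|$. Put $c_i=(N+N_i)/2-1$, except that $c_i=(N+N_i-3)/2$ for even orthogonal groups. Let $X_i$ be the locally symmetric space of $GL_{N_i}/F'$ at a small level $K_i$ which is maximal outside $S$. Let $H_i\subset H^*(X_i,\mathbf E_i)$ be the eigenspace of $\tau_i\nu^{c_i}$, for the coefficient system with the matching infinitesimal character. It is nonzero (Lemma 2.5). Denote its lowest degree by $b_i$.

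**1.2.3. Archimedean operators.** Each $\pi_\infty$ is induced from a discrete series representation of a Levi subgroup. Deforming the inducing parameter to first order gives an action of a $\delta$-dimensional space $\mathfrak a^*$ on $H\otimes\mathbb C$. This is the action of [PV, §3]. The same deformations can be applied to $\tau_\infty$. They give a decomposition $\mathfrak a^*=\bigoplus\mathfrak a_i^*$ and an action of $\mathfrak a_i^*$ on $H_i\otimes\mathbb C$. The formulas are in §2.4.

**1.2.4. Derived Hecke correspondences.** Let $v\notin S$ be a finite place at which $G$ is split, with uniformizer $\varpi$ and residue field $\mathbb F_v$ of order $q_v$. Let $w,\bar w$ be the places of $F'$ above $v$; they coincide if $F'=F$. Put $m=q_v-1$ and fix an isomorphism $\mathbb F_v^\times\cong\mathbb Z/m$.

For a general linear group over $F'_w$, let $\mu(t)=\operatorname{diag}(t,1,\dots,1)$. For an orthogonal or symplectic group, let $\mu(t)$ act by $t,t^{-1}$ on a hyperbolic pair of lattice vectors, and trivially on their orthogonal complement. For an integer $j\ne0$, the element $g=\mu(\varpi)^j$ defines a Hecke correspondence
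$$(c_1,c_2):C[g]\rightrightarrows X.$$
Its level at $v$ reduces to a parabolic subgroup over $\mathbb F_v$ whose Levi factor is the centralizer of $\mu$. The $GL_1$-coordinate of that Levi factor, raised to the power $\operatorname{sgn}(j)$, defines a class $\langle\alpha\rangle\in H^1(C[g],\mathbb Z/m)$. Put
$$T_{w,j}(h)=c_{1*}\bigl(\langle\alpha\rangle\cup c_2^*h\bigr).$$
This is an operator of degree one on cohomology modulo $m$. The same definition applies to $X_i$. If $G=SO(2)$, we let $T_{w,j}$ denote the sum of the operators for $j$ and $-j$.

Let $H_{\mathfrak o}$ and $H_{i,\mathfrak o}$ be the lattices of integral classes defined in §2.1. A bar denotes reduction modulo $m$.

### 1.3. Theorem

*Suppose that $E$ is well spaced and that $H$ has transfer $\tau$. Put*
$$V_i=\{x\in\mathfrak a_i^*:\ xH_i^{b_i}\subset H_i^{b_i+1}\},\qquad V=V_1\oplus\dots\oplus V_r .$$

1. *The space $V$ is a $k$-form of $\mathfrak a^*$, and it preserves the rational cohomology $H$. Hence $\wedge^*V\otimes_kH^b\to H$ is an isomorphism.*
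2. *Let $V_{\mathfrak o}\subset V$ be the lattice of elements which preserve $H_{\mathfrak o}$ and map each $H^{b_i}_{i,\mathfrak o}$ into $H_{i,\mathfrak o}$. There is an integer $d\ge1$ such that, for all $v,w,j$ as in §1.2.4, there exists $t=(t_i)\in V_{\mathfrak o}$ with*
$$d\,T_{w,j}\,\bar h=\overline{t\,h}\qquad(h\in H_{\mathfrak o}),$$
$$d\,(T_{w,j}+T_{\bar w,-j})\,\bar h_i=\overline{t_i\,h_i}\qquad(h_i\in H_{i,\mathfrak o}^{b_i},\ 1\le i\le r).$$

The space $V$ is defined on the general linear groups alone. The integer $d$ is independent of $v$, whereas the modulus $q_v-1$ is unbounded.

### 1.4. Corollary

*Keep these hypotheses.*

1. *Let $p$ be any prime. Consider an endomorphism of $H^*(X,\mathbf E_{\mathfrak o}\otimes\mathbb Z_p)$ which, modulo each $p^a$, is a polynomial in Hecke operators away from $S$ and $p$ and in operators $T_{w,j}$ with $p^a\mid q_v-1$. It acts on $H\otimes\mathbb Q_p$ through $\wedge^*V\otimes\mathbb Q_p$.*
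2. *Let $x$ be the product of the basis vectors of $\mathfrak a^*$ given in §2.4. Then $xH^b=R\cdot H^{b+\delta}$, where the scalar $R=\prod R_i\in\mathbb C^\times/k^\times$ has factors $R_i$ depending only on $\tau_i\nu^{c_i}$.*
3. *If eigenspaces on two inner forms as in §1.2.1 have the same transfer, then they have the same $V$ and the same $R$. The same $d$ and $t$ can be used for both.*

Part (3) has content already when $\delta=1$. For quaternion algebras it says that the Jacquet–Langlands correspondence extends to derived Hecke operators (§8.1).

### 1.5. What is not proved

The conjectures of [PV] and [Ve] also assert that $V$ is dual to motivic cohomology. We obtain such an identification only where the relevant motivic classes are units (§§8.2, 8.3). In general the adjoint motive is not known to exist.

We do not prove that the derived Hecke operators span $V$. The spacing condition is essential to the method, and it excludes trivial coefficients.

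### 1.6. Related literature

Under hypotheses on Galois representations, Venkatesh [Ve] and Galatius and Venkatesh [GV] obtain a free $p$-adic exterior algebra action by patching, one prime $p$ at a time. Molin [Mol] does this for $GL_n$ over CM fields in characteristic zero. These results do not give a rational structure. The analogous conjecture for weight one forms [HV] has been proved in dihedral cases [DHRV, Zh], and Sahu [Sa] treats the Hecke-trivial cohomology of division algebras. The independence of periods of the inner form is predicted in [PV, §1.4]. Periods of quaternionic forms are studied from this point of view in [GuM].

Several ingredients of our proof are borrowed.

- Deducing rationality from the image of restriction to the boundary is Harder's method [Ha, HR].
- The pole we use is a familiar test for functoriality; see [GRS].
- Lemma 5.1 is a form of the nonvanishing theorem of Rohlfs and Speh [RS]; compare Mundy [Mu].
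- Section 4 follows the analysis of Hecke correspondences at the boundary in [GM, §§7, 13] and [Sc, §V.2]. The cancellation in its last step is the localization principle behind the derived Satake isomorphism [Ve, §3].

By that isomorphism, if $p^a\mid q_v-1$ and $p$ does not divide the order of the Weyl group, the $T_{w,j}$ generate the degree one part of the local derived Hecke algebra modulo $p^a$, as a module over the ordinary Hecke algebra. For even orthogonal groups they generate its $O(W)$-invariant part. We do not use this.

### 1.7. List of symbols

- §2: $d_0$, $H_{\mathfrak o}$, $T(g,\alpha)$, $H^*(B)$, $\sigma_a$, $\Sigma$, $\Sigma_i$, $x_a$, $\Lambda$.
- §3: $\widetilde G$, $P$, $M$, $\mathcal U$, $I^\pm$, $\widetilde E$, $E^\pm$, $\mathcal A_1$, $J$.
- §4: $Y_P$, $X_P$, $\kappa^\pm$, $\rho^\pm$, $\Theta$.
- §6: $\rho$, $\Delta_i$, $\Psi$.

## 2. Notation and terminology

**2.1. Spaces and local systems.** For a reductive or parabolic group $L$ over $F$ and a neat level $K$, we use the space $L(F)\backslash L(\mathbb A)/K_\infty K$. We do not divide by the split center; this changes the usual space only by a Euclidean factor. Each component is a classifying space for an arithmetic group, and has the homotopy type of a finite complex.

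Given a representation $E$, choose an $\mathfrak o$-lattice whose completion $\widehat E$ is $K$-stable. The local system $\mathbf E_{\mathfrak o}$ has fiber $E\cap g_f\widehat E$ over $g$. Its reduction modulo $m$ is associated to the action of the components of $K$ above $m$. It is therefore preserved by right translation by $L(F_v)$ if $v\nmid m$.

Only finitely many spaces and local systems occur, apart from the correspondences themselves. Let $d_0\ge1$ kill the torsion in all their integral cohomology groups. Then $d_0H^*(X,\mathbf E_{\mathfrak o})$ is torsion free. We let $H_{\mathfrak o}$ be its intersection with $H$, and define $H_{i,\mathfrak o}$ likewise.

**2.2. Decorated correspondences.** Let $g\in L(F_v)$. Put $K_g=K_v\cap gK_vg^{-1}$, and let $\alpha:K_g\to\mathbb Z/m$ be a character. The correspondence $C[g]$ has level $K^vK_g$. Here $c_1$ is the projection and $c_2$ is right translation by $g$. Write
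$$T(g,\alpha)=c_{1*}(\langle\alpha\rangle\cup c_2^*(\cdot)).$$
If $\alpha$ is defined only on an open subgroup of $K_g$, the same formula makes sense on the corresponding covering of $C[g]$. By the projection formula it gives $T(g,\operatorname{cor}\alpha)$. These operators commute with Hecke correspondences and changes of level at other places.

**2.3. Induced modules.** For a Harish-Chandra module $B$ we abbreviate by $H^*(B)$ its relative Lie algebra cohomology, with the finite dimensional coefficients given by the context. The symbols $\times$ and $\rtimes$ denote normalized parabolic induction.

Let $Q=LU$ be a parabolic subgroup of a real reductive group, and let $E'$ be an irreducible finite dimensional representation of that group. Let $B$ be an $L$-module with a generalized infinitesimal character. By Kostant's theorem, at most one constituent $E_L\subset H^\ell(\mathfrak u,E')$, for one $\ell$, has the dual infinitesimal character. For unnormalized induction, Shapiro's lemma and projection to $E_L$ give an isomorphism [BW, III.3.3]
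$$H^*(\mathfrak g,K;\operatorname{Ind}B\otimes E')\ \cong\ H^{*-\ell}(\mathfrak l,K_L;B\otimes E_L).\tag{2.3.1}$$
It is natural in $B$, so it commutes up to sign with connecting homomorphisms.

Suppose $B$ is in the discrete series modulo the split center $A_L$. Then $H^*(B)$ is either zero, or a line in degree $\frac12\dim(L/A_LK_L)$ tensored with $\wedge^*\mathfrak a_L^*$. Multiplication by $x\in\mathfrak a_L^*$ is the connecting homomorphism of the first order deformation of $B$ in the direction $x$.

**2.4. The archimedean components.** From now on $E$ is well spaced and $H$ has transfer $\tau$. The highest weight of $E$ is regular, so each $\pi$ contributing to $H$ is tempered at infinity [VZ]. There are three kinds of archimedean place $v$ [BW, III.5].

- **(GL)** $G$ is unitary and $v$ splits as $w\bar w$. Then $G_v=GL_N(F'_w)$ and $\pi_v=\tau_w=\sigma_1\times\dots\times\sigma_s$. Each $\sigma_a$ is a unitary character of $GL_1$ or a discrete series representation of $GL_2(\mathbb R)$. The factors of $\tau_{\bar w}$ are the $\sigma_a^\vee$.
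- **(C)** $G$ is not unitary and $v$ is complex. Then $\pi_v=\sigma_1\times\dots\times\sigma_s\rtimes1$, with unitary characters $\sigma_a$. The factors of $\tau_v$ are the $\sigma_a$, the $\sigma_a^\vee$, and, if $G$ is symplectic, the trivial character.
- **(R)** In the remaining cases $v$ is real and $\pi_v$ is in the discrete series. A group $SO(p,q)$ with $pq$ odd cannot occur, since the weight 0 would then appear twice.

Let $\Sigma_v$ index the $\sigma_a$ at $v$, and let $\Sigma=\coprod\Sigma_v$. Then $|\Sigma|=\delta$. The space $\mathfrak a^*$ has a basis $\{x_a\}_{a\in\Sigma}$, where $x_a$ is the connecting homomorphism for the deformation
$$\sigma_a\rightsquigarrow\sigma_a\nu^\epsilon,\qquad\epsilon^2=0.$$
By §2.3, $H\otimes\mathbb C$ is free over $\Lambda=\wedge^*\mathfrak a^*$, and is generated in degree $b$.

The factors $\sigma_a$ and $\sigma_a^\vee$ belong to one and the same $\tau_i$. This partitions $\Sigma$ into sets $\Sigma_i$, and $\mathfrak a_i^*$ is the span of the $x_a$ with $a\in\Sigma_i$. Such an $x_a$ acts on $H_i\otimes\mathbb C$ by the simultaneous deformation
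$$\sigma_a\rightsquigarrow\sigma_a\nu^{\epsilon},\qquad\sigma_a^\vee\rightsquigarrow\sigma_a^\vee\nu^{-\epsilon}.$$
For $a\notin\Sigma_i$ we let $x_a$ act on $H_i\otimes\mathbb C$ by zero.

**2.5. Lemma.** *For small $K_i$ the space $H_i$ is nonzero, and $\mathfrak a_i^*\otimes_k H_i^{b_i}\to H_i^{b_i+1}\otimes\mathbb C$ is injective.*

**2.6. Proof.** Write $n=N_i$ and $\pi'=\tau_i\nu^{c_i}$. The representation $\pi'_\infty$ is essentially tempered, with regular integral infinitesimal character. So it has cohomology, provided that $-1$ acts trivially on $\pi'_w\otimes E_{i,w}$ whenever $n$ is odd and $w$ is a real place of $F'$ [Cl, §3].

In that situation $G$ is symplectic, or unitary with $N$ odd. The central sign of $\tau_w$ is $+1$: in the first case its parameter has determinant one, and in the second case $H\neq0$. The part of $\tau_w$ outside $\tau_{i,w}$ consists of $(N-n)/2$ discrete series with integer weights, each of central sign $-1$. So $\pi'_w$ has sign $(-1)^{(N-n)/2}=(-1)^{c_i}$. This is the sign of $E_{i,w}$.

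By [Fr] and [JS], the generalized eigenspace of $\pi'$ is its cuspidal contribution. With our convention on the center, this is
$$(\pi'_f)^{K_i}\otimes H^*(\pi'_\infty)/x_0H^*(\pi'_\infty),$$
where $x_0$ is the operator for the overall twist by $\nu^\epsilon$. It is cup product with the exact form $d\log\nu$. The directions $x_0$ and $x_a$ ($a\in\Sigma_i$) are linearly independent, so injectivity follows from §2.3. ∎

## 3. The auxiliary group

**3.1.** Fix $i$ until §6.4, and write $n=N_i$. Let $\widetilde W=U\oplus W\oplus U^*$, where $U$ and $U^*$ are dual isotropic spaces of dimension $n$. Let $\widetilde G$ be the corresponding classical group. The stabilizer of $U$ is a maximal parabolic subgroup $P=M\mathcal U$, with $M=GL(U)\times G$. Write $\mathfrak n$ for the Lie algebra of $\operatorname{Res}_{F/\mathbb Q}\mathcal U$. The square root of the modulus character of $P$ is $\nu^{c_i+1}$.

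If $G$ is orthogonal then $n$ is even, because the weights of $\tau_i$ are nonzero and symmetric about zero. So in all cases $\widetilde G$ contains an element which exchanges $U$ and $U^*$ and fixes $W$ pointwise. It carries $\tau_i\nu^z\boxtimes\pi$ to $\tau_i\nu^{-z}\boxtimes\pi$.

Let $\Pi$ be the sum of the isotypic components of the cuspidal spectrum of $G$ which contribute to $H$. Put
$$I^\pm=\tau_i\nu^{\pm1}\rtimes\Pi .$$
Thus $I^-$ is the unnormalized induction of $\tau_i\nu^{c_i}\boxtimes\Pi$.

The weights of $I^\pm$ are those of $\Pi$, together with the numbers $\lambda\pm1$ for each weight $\lambda$ of $\tau_i$. They are distinct because $E$ is well spaced. So $I^\pm$ has the infinitesimal character of the dual of an algebraic representation $\widetilde E$. Let $E^\pm\subset H^{\ell^\pm}(\mathfrak n,\widetilde E)$ be the constituent attached to $I^\pm$ by §2.3. Then $E^-=E_i\boxtimes E$.

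Let $\mathcal A$ be the space of automorphic forms on $\widetilde G$ with this generalized infinitesimal character. By Franke's theorem [Fr, Theorem 18], $H^*(\mathcal A)^{\widetilde K}$ is the cohomology of the space $\widetilde X$ of level $\widetilde K$, with coefficients $\widetilde{\mathbf E}\otimes\mathbb C$. Outside $S$ we always take $\widetilde K$ to be the stabilizer of the sum of the given lattices in $U$, $W$ and $U^*$.

The decomposition by cuspidal support [FS, §1], [MW, III.3.2] gives $\mathcal A=\mathcal A_1\oplus\mathcal A_2$, where $\mathcal A_1$ is the part supported on $\tau_i\nu^{\pm1}\boxtimes\Pi$. The constant term along $P$ is an embedding
$$(c^+,c^-):\mathcal A_1\hookrightarrow I^+[y]\oplus I^-[y],\qquad y=\log\nu .$$
Put $J=\ker c^+$.

**3.2. Lemma.** *The map $c^+$ is surjective. Moreover, if $\Pi=\bigoplus\pi$ is a decomposition into irreducibles, then*
$$c^-(J)=\bigoplus_\pi J_\infty(\pi)\otimes J_f(\pi)\ \subset\ I^-.$$
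*Here $J_\infty(\pi)$ is the unique irreducible submodule of $\tau_{i,\infty}\nu^{-1}\rtimes\pi_\infty$, and it is unitary. The module $J_f(\pi)$ has a nonzero vector fixed by $\widetilde K^S$.*

**3.3. Proof.** Let $\phi_z$ be a section of $\tau_i\nu^z\rtimes\Pi$ which is a Laurent polynomial in $z-1$. The residue at $z=1$ of its Eisenstein series lies in $\mathcal A_1$. Its image under $c^+$ is the residue of $\phi_z$, which is an arbitrary element of $I^+[y]$.

The forms in $J$ have negative exponents, so they are square integrable [MW, I.4.11]. By Langlands' theory they are exactly the residues at $z=1$ of the Eisenstein series of holomorphic sections, and the poles are at most simple [MW, IV.3.11, V.3.13]. Hence $c^-(J)$ is the image of the residue of the intertwining operator.

This operator respects the decomposition of $\Pi$. Its archimedean factor converges at $z=1$, and has image $J_\infty(\pi)$ by the Langlands classification. On spherical vectors, the product of its factors at the finite places outside $S$ is
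$$\frac{L^S(z,\tau_i\times\tau^\vee)\,L^S(2z,\tau_i,\mathsf r)}{L^S(z+1,\tau_i\times\tau^\vee)\,L^S(2z+1,\tau_i,\mathsf r)},$$
where $\mathsf r$ is a symmetric square, exterior square or Asai representation.

At $z=1$, three of these are absolutely convergent Euler products. The remaining one has a pole, because $L^S(z,\tau_i\times\tau_i^\vee)$ has a pole [JS] and its other factors do not vanish [Sh]. A local intertwining operator at a place of $S$ is never identically zero at any value of $z$, as one sees from sections supported on the open Bruhat cell. So the residue is nonzero on some vector which is spherical outside $S$.

Finally, $J_\infty(\pi)$ is unitary because it occurs in a space of square integrable forms. ∎

## 4. Restriction to the boundary

**4.1. The strata.** Put
$$Y_P=P(F)\backslash\widetilde G(\mathbb A)/\widetilde K_\infty\widetilde K,\qquad X_P=M(F)\,\mathcal U(\mathbb A)\backslash\widetilde G(\mathbb A)/\widetilde K_\infty\widetilde K .$$
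Up to a factor $\mathbb R$, these are the unions of the strata of type $P$ in the Borel–Serre and the reductive Borel–Serre compactifications. By the Iwasawa decomposition they are finite disjoint unions of spaces as in §2.1, for the groups $P$ and $M$, with levels $\widetilde K^S\cap P$ and $\widetilde K^S\cap M$ outside $S$.

There is a projection $Y_P\to\widetilde X$. There is also a fiber bundle $f:Y_P\to X_P$, whose fibers are compact nilmanifolds of dimension $u=\dim\mathfrak n$. The top homology of the fibers is a lattice in the local system attached to $\wedge^u\mathfrak n$.

**4.2. The restriction maps.** By Poincaré duality for $\mathfrak n$, the projection $H^{\ell^\pm}(\mathfrak n,\widetilde E)\to E^\pm$ is a class
$$\kappa^\pm\in H^{u-\ell^\pm}\bigl(\mathfrak n,\operatorname{Hom}(\widetilde E,E^\pm)\otimes\wedge^u\mathfrak n\bigr)^M .$$
This group is the algebraic cohomology of $P$ [Ho]. So $\kappa^\pm$ is represented by a polynomial cocycle, and it restricts to a rational cohomology class on $Y_P$.

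A polynomial cocycle has bounded denominators on a compact subgroup of $P(\mathbb A_f)$. So after multiplication by one integer, it also defines, for every prime $p$, an integral class of the level group at $p$. The pullback of that class to $Y_P$ agrees rationally with $\kappa^\pm$. Multiplying further, to clear denominators and torsion, we may assume:

> $\kappa^\pm$ is an integral class on $Y_P$ whose $p$-adic realization, for every $p$, is pulled back from the level group at $p$.

Define
$$\rho^\pm:H^*(\widetilde X,\widetilde{\mathbf E}_{\mathfrak o})\to H^{*-\ell^\pm}(X_P,\mathbf E^\pm_{\mathfrak o}),\qquad\rho^\pm(\xi)=f_!\bigl(\xi|_{Y_P}\cup\kappa^\pm\bigr).$$
Here $f_!$ is integration over the fiber, normalized by $f_!(f^*a\cup b)=a\cup f_!b$. The same formula applies modulo $m$.

Over $\mathbb C$, the class $\kappa^\pm$ is represented by an invariant differential form, and integration over the fiber takes the constant term. So on $H^*(\mathcal A)$ the map $\rho^\pm$ is, up to a nonzero scalar, the constant term followed by Shapiro's isomorphism and the projection to $E^\pm$, as in (2.3.1).

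**4.3. Proposition.** *Let $v,w,j,m$ be as in §1.2.4. Let $\widetilde T$ be the operator $T_{w,j}$ of $\widetilde X$. Let $\Theta$ be the operator on $X_P$ which is the sum of $T_{w,j}+T_{\bar w,-j}$ for the factor $GL(U)$ and $T_{w,j}$ for the factor $G$. Then, on cohomology modulo $m$,*
$$2\,\rho^\pm\widetilde T=2\,\Theta\rho^\pm .$$

**4.4. Proof.** Let $K_P=K_MK_{\mathcal U}$ be the intersection of $\widetilde K_v$ with $P(F_v)$. Then $\widetilde G(F_v)/\widetilde K_v=P(F_v)/K_P$. The covering $c_1$ of $\widetilde X$ is associated to the finite $\widetilde K_v$-set
$$Z=\widetilde K_v\,\mu(\varpi)^j\,\widetilde K_v/\widetilde K_v .$$
Its pullback to $Y_P$ is a disjoint union of correspondences for $P$, one for each $K_P$-orbit in $Z$. We compute the contribution of the orbit of $g\in P(F_v)$.

*Step 1. Descent to $X_P$.* Let $\bar g$ be the image of $g$ in $M(F_v)$. Let $L\subset K_M$ be the image of the stabilizer of $gK_P$. The decorating character is trivial on the unipotent part of this stabilizer, since $m$ is prime to the residue characteristic. It thus descends to a character $\alpha$ of $L$.

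The correspondence for $P$ is a nilmanifold bundle over the correspondence for $M$ of level $L$, and $c_1,c_2$ restrict to finite coverings on the fibers. By §4.2 we have $c_1^*\kappa^\pm=c_2^*\kappa^\pm$ modulo $m$. The identification of the two pullbacks of $\wedge^u\mathfrak n$ used here differs from the one given by orientations by the modulus of $g$. That is a power of $q_v$, hence is $1$ modulo $m$.

Fiber integration commutes with $c_{1*}$, and it commutes with $c_2^*$ up to the degree of $c_2$ on the fibers. So the contribution of the orbit is an integer multiple of
$$T(\bar g,\operatorname{cor}\alpha)\circ\rho^\pm .$$

*Step 2. Orbits which meet $M$.* Here we may take $g=\mu'(\varpi)^j$, where $\mu'$ runs through the Weyl conjugates of $\mu$ modulo the Weyl group of $M$. Then $L=K_M\cap gK_Mg^{-1}$. The degree on the fibers is a product of indices of subgroups of root groups, so it is a power of $q_v$. The cocharacter $\mu'$ scales a basis vector in $U$, in $U^*$ or in $W$. The corresponding operators are the three terms of $\Theta$.

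*Step 3. The other orbits.* Let $A\cong\mathbb F_v^\times$ be the group of Teichmüller elements $t$, acting by $t,1,t^{-1}$ on $U,W,U^*$. It is central in $K_M$, and it acts by $t$ and $t^2$ on the two graded pieces of $\mathcal U$.

If $t\ne\pm1$, then $t-1$ and $t^2-1$ are units. Hence $x\mapsto x^{-1}txt^{-1}$ is a bijection both of $\mathcal U(F_v)$ and of $K_{\mathcal U}$. It follows that every element of $tK_{\mathcal U}$ is $K_{\mathcal U}$-conjugate to $t$, and that the fixed points of $t$ in $P(F_v)/K_P$ lie in $M(F_v)/K_M$. So if the orbit does not meet $M$, then $L\cap A\subset\{\pm1\}$.

In that case $2[LA:L]$ is a multiple of $m$. Since $A$ is central, the corestriction of $\alpha$ to $LA$ is $x\mapsto\alpha(x^{[LA:L]})$, and this is killed by 2. Therefore $2\operatorname{cor}\alpha=0$. ∎

## 5. The Langlands submodule at infinity

By a *standard module* we mean a representation of a real reductive group which is induced from the discrete series of a cuspidal parabolic subgroup, with a parameter whose real part is antidominant. We consider only those whose infinitesimal character is dual to that of the coefficient system. Each has a unique irreducible submodule.

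**5.1. Lemma.** *Let $I$ be a standard module with irreducible submodule $I_0$. Suppose $H^*(I)$ is nonzero and begins in degree $\beta$. Then $H^p(I_0)\to H^p(I)$ is bijective for $p\le\beta$.*

**5.2. Proof.** Let $D$ be the dimension of the symmetric space and $\vartheta$ the Cartan involution. Let $I'$ be any standard module, induced from $Q=LU$ with parameter $\gamma$. Up to an additive constant, its length in the sense of Vogan is
$$l(I')=\tfrac12\dim\mathfrak a_L+\tfrac12\,\#\{\alpha:\langle\gamma,\alpha\rangle>0>\langle\gamma,\vartheta\alpha\rangle\}.$$

The degree $\ell$ in (2.3.1) is the number of roots of $\mathfrak u$ which are positive on $\gamma$. The involution $\alpha\mapsto-\vartheta\alpha$ permutes the roots of $\mathfrak u$. By antidominance, a root of $\mathfrak u$ and its image are never both positive on $\gamma$. So the set counted in $l(I')$ has $\dim\mathfrak u-2\ell$ elements. By §2.3, the cohomology $H^*(I')$ is zero or begins in degree $D/2-l(I')$.

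Every composition factor of $I'/I'_0$ is the irreducible submodule of a standard module of smaller length [Vo, Proposition 8.6.19]. By induction on the length, $H^p(I'_0)=0$ for $p<D/2-l(I')$. Consequently $H^p(I/I_0)=0$ for $p\le\beta$. ∎

**5.3.** Fix an irreducible $\pi\subset\Pi$ and an archimedean place $v$. Put $I_v=\tau_{i,v}\nu^{-1}\rtimes\pi_v$, and let $J_v$ be its irreducible submodule. By (2.3.1),
$$H^*(I_v)=H^*(\tau_{i,v}\nu^{c_i})\otimes H^*(\pi_v),\tag{5.3.1}$$
up to a shift. The lowest degree part is a line $\mathbb C\omega$. For $a\in\Sigma_v$ we deform both inducing factors as in §2.4. The connecting homomorphism is $x_a\otimes1+1\otimes x_a$, and we denote it again by $x_a$. Tensor products of operators are always taken in the graded sense.

**5.4. Proposition.** *In case* (R), *the image of $H^*(J_v)\to H^*(I_v)$ contains $\omega$ and is zero in the next degree. In cases* (GL) *and* (C), *it is the submodule generated by $\omega$ under the $x_a$, $a\in\Sigma_v$.*

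**5.5. Proof.** The image contains $\omega$ by Lemma 5.1.

In case (R) the group $\widetilde G_v$ has a compact Cartan subgroup, and $J_v$ is unitary by Lemma 3.2. So its cohomology lies in degrees of one parity [VZ]. This proves the first assertion.

Now consider cases (GL) and (C).

*Step 1. Regrouping.* For $a\in\Sigma_v$ put
$$B_a=\begin{cases}\sigma_a\nu^{-1}\times\sigma_a\times\sigma_a\nu&\text{if }a\in\Sigma_i,\\ \sigma_a&\text{otherwise.}\end{cases}$$
The third factor in the first line comes from the factor $\sigma_a^\vee\nu^{-1}$ of $\tau_i\nu^{-1}$. If $G$ is symplectic and $n$ is odd, there is one more block, namely the representation $B_0=\nu^{-1}\rtimes1$ of $Sp_2(\mathbb C)$.

We claim that $I_v$ is isomorphic to the representation induced from $\bigotimes B_a$, in such a way that the deformation $x_a$ becomes the twist of $B_a$ by $\nu^\epsilon$.

The two representations are induced from the same discrete series of the same Levi subgroup, with the same deformations, along two different parabolic subgroups. The two positive systems agree on the roots inside the blocks, since in both the exponents are negative there. So the intertwining operator between them is a product of rank one operators attached to roots outside the blocks [SV, §3].

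Each of these is the operator for $\sigma\nu^e\times\sigma'$, or its analogue for a complex group of rank one. Here $|e|\le2$, and $\sigma,\sigma'$ are distinct factors of $\tau$ at the given place. Such a representation is reducible only if a weight of $\sigma$ and a weight of $\sigma'$ differ by less than $|e|$; see [Sp1] for the real groups. The spacing condition excludes this. Each rank one operator depends on a single complex parameter, so it can be normalized to be holomorphic and invertible near our point. This proves the claim.

*Step 2. The submodule.* Let $A_a$ be the irreducible submodule of $B_a$. For $a\in\Sigma_i$ it is a unitary character of $GL_3$, or a Speh representation of $GL_6(\mathbb R)$. For the other $a\in\Sigma_v$ it equals $B_a$, and $A_0$ is trivial. All of these are unitary [Sp2].

So the representation induced from $\bigotimes A_a$ is a semisimple submodule of $I_v$. It must be $J_v$.

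*Step 3. Cohomology.* By (2.3.1), our map is the tensor product of the maps $H^*(A_a)\to H^*(B_a)$. For $a\ne0$, both sides contain the factor $\wedge^*(x_a)$ coming from the center. Remove it.

For $a\in\Sigma_i$ or $a=0$, what remains of $H^*(B_a)$ occupies at most three consecutive degrees. The lowest is a line, and by Lemma 5.1 it is also the lowest cohomology of $A_a$. What remains of $H^*(A_a)$ is, up to a shift, the cohomology of $SU(3)$, of $SU(3)/SO(3)$ or of $SU(2)$ [Sp2, VZ]. These vanish in degrees 1 and 2. So the image is exactly the lowest line. For the other indices, both sides are that line. ∎

## 6. The diagonal

**6.1.** Evaluation at the identity maps $J_f(\pi)^{\widetilde K^S}$ to the vectors of $(\tau_i\nu^{c_i}\boxtimes\pi)_f$ which are spherical outside $S$. This map is nonzero by Lemma 3.2. It is equivariant for $M(F_S)$, so it is surjective.

Choose $\widetilde K_S$ so small that $\widetilde K$ is neat, that $\widetilde K\cap P$ projects into $K_i\times K$, and that every vector fixed by $K_i\times K$ comes from a vector fixed by $\widetilde K$. Let
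$$\rho:H^*(\widetilde X,\widetilde{\mathbf E})\to H^{*-\ell^-}(X_i\times X,\mathbf E_i\boxtimes\mathbf E)$$
be the map $\rho^-$, followed by restriction to the piece of $X_P$ indexed by the identity coset, followed by transfer to level $K_i\times K$. We multiply it by an integer so that it is defined on integral cohomology. Proposition 4.3 holds for $\rho$, with
$$\Theta=(T_{w,j}+T_{\bar w,-j})\otimes1+1\otimes T_{w,j}.$$

Let $e$ be the Hecke projector onto $H_i\otimes H$, and put
$$\Delta_i=e\rho(\ker\rho^+)\subset H_i\otimes H .$$
This is a $k$-subspace. Let $\overline H_i=H_i^{b_i}\oplus H_i^{b_i+1}$, regarded as a quotient of $H_i$. Let $\overline\Delta_i$ be the image of $\Delta_i$ in $\overline H_i\otimes H$.

**6.2. Proposition.** *We have $\Delta_i\subset\rho(\ker\rho^+)$. The space $\overline\Delta_i\otimes\mathbb C$ is generated by $H_i^{b_i}\otimes H^b$ under the operators $x\otimes1+1\otimes x$, for $x\in\mathfrak a^*$.*

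**6.3. Proof.** We may work over $\mathbb C$, and use the description of $\rho^\pm$ by constant terms.

On $H^*(\mathcal A_1)$ the map $\rho^+$ factors through $H^*(I^+[y])$. Indeed, the component $I^-[y]$ has the wrong central character on $M$ to have cohomology with coefficients $E^+$. By (2.3.1), and Franke's theorem for $M$, the space $H^*(I^+[y])^{\widetilde K}$ is a direct summand of the cohomology of $X_P$. The image of $H^*(\mathcal A_2)$ lies in the complementary summand, since its cuspidal support is different. For the same reason $e\rho$ vanishes on $H^*(\mathcal A_2)$.

So $\Delta_i$ is the image under $e\rho$ of the kernel of $H^*(\mathcal A_1)^{\widetilde K}\to H^*(I^+[y])^{\widetilde K}$. By Lemma 3.2 this kernel is the image of $H^*(J)^{\widetilde K}$. On it, $\rho$ already takes values in $H_i\otimes H$. This proves the first assertion.

By Lemma 3.2 and the choice of $\widetilde K$, the space $\Delta_i$ is the image in $H_i\otimes H$ of
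$$\bigoplus_\pi\ (\tau_i\nu^{c_i}\boxtimes\pi)_f^{K_i\times K}\otimes\bigotimes_{v\mid\infty}\operatorname{im}\bigl(H^*(J_v)\to H^*(I_v)\bigr).$$
At a place of type (R), $H^*(\pi_v)$ lies in a single degree. So by Proposition 5.4, any class in the image above $\omega$ has degree at least two above the lowest in the first factor of (5.3.1). Such classes disappear in $\overline H_i\otimes H$. The second assertion now follows from Proposition 5.4 at the remaining places. ∎

**6.4.** Now let $i$ vary. Consider tuples $(\theta,\theta_1,\dots,\theta_r)$, where $\theta$ is a linear endomorphism of $H$ of degree one and $\theta_i\in\operatorname{Hom}(H_i^{b_i},H_i^{b_i+1})$. The operator $\theta_i\otimes1+1\otimes\theta$ induces a map
$$\Delta_i\to(\overline H_i\otimes H)/\overline\Delta_i .$$
Let $\Psi$ be the $k$-linear map which sends a tuple to the collection of these maps.

**6.5. Lemma.** *The kernel of $\Psi\otimes\mathbb C$ consists exactly of the tuples given by the action of an element $x\in\mathfrak a^*$.*

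**6.6. Proof.** Such tuples lie in the kernel by Proposition 6.2. For the converse, extend scalars to $\mathbb C$. Write $H=\Lambda\otimes H^b$, and let $\iota_a$ be the contraction dual to $x_a$. Put $s=(-1)^{b_i}$. Then $\overline\Delta_i$ is spanned by the elements
$$h'\otimes h+s\sum_{a\in\Sigma_i}x_ah'\otimes\iota_ah\qquad(h'\in H_i^{b_i},\ h\in H).\tag{6.6.1}$$
Indeed, applying $x\otimes1+1\otimes x$ to (6.6.1) gives $s$ times the same expression with $h$ replaced by $xh$.

Let $(\theta,\theta_1,\dots,\theta_r)$ lie in the kernel. On $H^b$ write $\theta=\sum_ax_a\phi_a$, with $\phi_a\in\operatorname{End}(H^b)$. Apply $\theta_i\otimes1+1\otimes\theta$ to $h'\otimes h$, with $h\in H^b$, and compare with (6.6.1). This gives
$$\theta_ih'\otimes h=\sum_{a\in\Sigma_i}x_ah'\otimes\phi_ah .$$
For $h'\ne0$ the vectors $x_ah'$ are linearly independent, by Lemma 2.5. So each $\phi_a$ preserves every line and is a scalar, and $\theta_i=\sum_{a\in\Sigma_i}\phi_ax_a$.

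Subtracting the action of $\sum\phi_ax_a$, we may assume that all $\theta_i$ vanish and that $\theta$ vanishes on $H^b$. Now $1\otimes\theta$ preserves the span of the elements (6.6.1). This says that $\iota_a\theta=-\theta\iota_a$ for $a\in\Sigma_i$. Since $i$ is arbitrary, it holds for all $a$.

Suppose inductively that $\theta$ vanishes below the degree of $h$. Then $\theta h$ is killed by every $\iota_a$, so it lies in $H^b$. Its degree exceeds $b$, so it is zero. ∎

## 7. Proof of Theorem 1.3

**7.1. Rationality.** By Lemma 6.5, $\ker\Psi$ is a $k$-form of $\mathfrak a^*$ which preserves $H$. It is contained in $V$. By Lemma 2.5, $\dim_kV_i\le\dim\mathfrak a_i^*$. Hence $\ker\Psi=V$, which proves part (1).

**7.2. Bounded denominators.** We use the following remark. If $\varphi:A\to B$ is a homomorphism of finitely generated abelian groups, there is an integer $c\ge1$ such that, for every $m$,
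$$\varphi(a)\in mB\ \Longrightarrow\ ca\in\ker\varphi+mA.\tag{7.2.1}$$
One may take for $c$ the exponent of the torsion in the cokernel. Below, a *fixed multiple* means a multiple by a positive integer which is independent of $v,w,j$ and of the class considered.

Choose integral combinations of Hecke correspondences, $\mathsf e$ on $X$ and $\mathsf e_i$ on $X_i$, which are rationally $c_0$ times the projectors onto $H$ and $H_i$. We take $c_0$ so divisible that they map integral cohomology into $H_{\mathfrak o}$ and $H_{i,\mathfrak o}$.

These correspondences involve finitely many places. For $v$ among them, part (2) holds with $t=0$ as soon as $d$ is divisible by $q_v-1$. So we may assume that the derived Hecke operators at $v$ commute with $\mathsf e$ and the $\mathsf e_i$.

**7.3. Lifting the operators.** The Bockstein of a class modulo $m$ is torsion. So $d_0$ times any such class lifts to an integral class.

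For $h\in H_{\mathfrak o}$, lift $d_0T_{w,j}\bar h$ and apply $\mathsf e$. The result is well defined in $H_{\mathfrak o}/m$, and depends linearly on $h$. Since $H_{\mathfrak o}$ is projective, we obtain an endomorphism $\theta$ of $H_{\mathfrak o}$ of degree one. In the same way we obtain endomorphisms $\theta_i$ of $H_{i,\mathfrak o}$. They satisfy
$$\overline{\theta h}=c_0d_0\,T_{w,j}\bar h,\qquad\overline{\theta_ih_i}=c_0d_0\,(T_{w,j}+T_{\bar w,-j})\bar h_i .\tag{7.3.1}$$

**7.4. The lifted operators respect the diagonal.** Put $\mathcal L=H_{i,\mathfrak o}\otimes_{\mathfrak o}H_{\mathfrak o}$. It embeds in the integral cohomology of $X_i\times X$. Let $z\in\Delta_i\cap\mathcal L$. By Proposition 6.2, a fixed multiple of $z$ equals $\rho\xi$, for an integral class $\xi$ on $\widetilde X$ with $\rho^+\xi=0$.

Lift $2d_0\widetilde T\bar\xi$ to an integral class $\xi'$. By Proposition 4.3,
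$$\overline{\rho^+\xi'}=0,\qquad\overline{\rho\xi'}=2d_0\,\Theta\,\overline{\rho\xi}.$$
Apply (7.2.1) to $\rho^+$. It shows that a fixed multiple of $\xi'$ is congruent modulo $m$ to a class $\xi''$ with $\rho^+\xi''=0$.

By the definition of $\Delta_i$, a fixed multiple of $(\mathsf e_i\otimes\mathsf e)\rho\xi''$ lies in $\Delta_i\cap\mathcal L$. Its reduction is a fixed multiple of $\Theta\bar z$. Now use (7.3.1), and apply (7.2.1) to the embedding of $\mathcal L$. We find that a fixed multiple of
$$(\theta_i\otimes1+1\otimes\theta)z$$
lies in $(\Delta_i\cap\mathcal L)+m\mathcal L$.

**7.5. Conclusion.** Regard $\Psi$ as a homomorphism of lattices. Its source consists of the integral tuples. Its target consists of the maps from each $\Delta_i\cap\mathcal L$ to the image of $\mathcal L$ in $(\overline H_i\otimes H)/\overline\Delta_i$. Its kernel is $V_{\mathfrak o}$.

By §7.4, a fixed multiple of $\Psi(\theta,\theta_1,\dots,\theta_r)$ is divisible by $m$. Here each $\theta_i$ is restricted to degree $b_i$. By (7.2.1), a fixed multiple of the tuple is congruent modulo $m$ to an element $t\in V_{\mathfrak o}$. Together with (7.3.1), this is part (2). ∎

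**7.6. Proof of Corollary 1.4.** Ordinary Hecke operators act on $H_{\mathfrak o}\otimes\mathbb Z_p$ by scalars. A nonzero monomial contains at most $\dim X$ derived operators. So by the theorem, $d^{\dim X}$ times an endomorphism as in (1) agrees on $H_{\mathfrak o}$, modulo each $p^a$, with an element of $\wedge^*V_{\mathfrak o}\otimes\mathbb Z_p$. This module is compact, which proves (1).

For (2), let $R_i$ be the ratio of $\prod_{a\in\Sigma_i}x_a$ to a generator of the top exterior power of $V_i$.

For (3), the definitions of $V$ and $R$ involve only the $H_i$. Suppose that $(d,t)$ and $(d',t')$ serve for the two groups. Then $d't-dt'$ acts by zero modulo $m$ on each $H_{i,\mathfrak o}^{b_i}$. By Lemma 2.5 and (7.2.1), a fixed multiple of it is divisible by $m$ in both of the lattices $V_{\mathfrak o}$. Replace $d$ and $d'$ by the same multiple of $dd'$. ∎

## 8. Examples and special cases

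**8.1. Quaternion algebras.** Let $D$ be a quaternion algebra over any number field $F$, and let $G=PD^\times$. This is the special orthogonal group of the elements of trace zero. Here $E$ is well spaced exactly when it is nontrivial at every embedding. Conditions (T1) and (T2) hold for every cuspidal eigensystem, by the Jacquet–Langlands correspondence and strong multiplicity one.

Suppose that $F$ has one complex place, and that $D$ ramifies at all real places. Then $X$ is a union of hyperbolic 3-manifolds, $H=H^1\oplus H^2$, and $V$ is a line. A generator of $V$ gives a rational isomorphism $\phi_D:H^1\to H^2$ for every $D$ to which $\tau$ transfers. Given two such algebras, and a suitably scaled generator, there are numbers $\lambda_v\in\mathfrak o/(q_v-1)$ with
$$d\,T_{v,1}=\lambda_v\,\phi_D\quad\text{on }H^1_{\mathfrak o}$$
for both algebras and all $v\notin S$. The manifolds of non-conjugate algebras are incommensurable, and one may be compact while the other is not. They nevertheless have the same derived Hecke eigenvalues.

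**8.2. Dihedral forms.** Let $G=SO(2)$ be the norm one torus of a quadratic extension of $F$. Let $\chi$ be an algebraic character of $G$ whose weights are well spaced. Its transfer $\tau$ is a dihedral cuspidal representation of $GL_2$.

Let $\mathcal E$ be the group of units of norm one. Then $H=\wedge^*\operatorname{Hom}(\mathcal E,k)$, and the $x_a$ act by cup product with the logarithms of the archimedean absolute values. Hence $V=\operatorname{Hom}(\mathcal E,k)$. At a split place, with Hecke eigenvalue $\chi_v$, the operator $T_{v,j}$ is cup product with
$$\pm(\chi_v^{\,j}-\chi_v^{-j})\cdot\operatorname{red}_v,\qquad\operatorname{red}_v:\mathcal E\to\mathbb F_v^\times\cong\mathbb Z/m .$$

Theorem 1.3 transports both formulas to the lowest cohomology of $\tau\nu^{1/2}$ on $GL_2$. There the operators of $\mathfrak a^*$ are governed by the logarithms of the units in $\mathcal E$, and $T_{v,j}+T_{v,-j}$ by the discrete logarithms of the same units. This is the behavior predicted in [PV] and [Ve]. It is an analogue in singular cohomology of the weight one theorem of [DHRV].

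**8.3. Unitary groups of arbitrary rank.** Suppose $G$ is unitary and every $N_i$ equals 1. Let $\mathcal E$ be the group of units of $F'$ of norm one to $F$. Each $X_i$ is, up to homotopy, a union of tori, and $x_a$ acts through $\varepsilon\mapsto\log|\varepsilon/\bar\varepsilon|_a$. So
$$V=\operatorname{Hom}(\mathcal E,k)^N .$$
Let $\chi_{i,w}$ be the Hecke eigenvalue of $H_i$ at $w$. After multiplication by a fixed integer, $T_{w,j}$ acts on $H$, in all degrees, by
$$\pm\bigl(\chi_{1,w}^{\,j}\operatorname{red}_w,\ \dots,\ \chi_{N,w}^{\,j}\operatorname{red}_w\bigr).$$
The adjoint motive here contains $N$ copies of the Artin motive of $F'/F$. They contribute $\mathcal E^N$ to its motivic cohomology, and this group has the full expected rank $\delta$. So in this case both conjectures hold with respect to these units.
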